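\documentclass[12pt,reqno]{amsart}

\usepackage[margin=1in]{geometry}
\usepackage{amsfonts,amssymb,amsthm,mathrsfs}
\usepackage{enumitem}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}[definition]{Example}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem*{question}{Question}

\def\op{\operatorname}
\def\E{\mathscr{E}}
\def\F{\mathscr{F}}
\def\G{\mathscr{G}}
\def\HH{\mathscr{H}}
\def\I{\mathscr{I}}
\def\LL{\mathscr{L}}
\def\N{\mathscr{N}}
\def\OO{\mathscr{O}}
\def\PP{\mathbf{P}}
\def\m{\mathfrak{m}}
\def\Spec{\op{Spec}}
\def\Ann{\op{Ann}}
\def\Ext{\op{Ext}}
\def\sExt{\mathscr{E}\kern -.5pt xt}
\def\sHom{\mathscr{H}\kern -.5pt om}
\newcommand{\gf}[2]{\left[\frac{#1}{#2}\right]}
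\newcommand{\br}[1]{\langle #1\rangle}

\begin{document}

\title[Threefolds as zero loci of rank two bundles]{Threefolds in $\PP^5$ are zero loci of rank two bundles in characteristic two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in characteristic two every smooth threefold in $\PP^5$ is, as a set, the zero locus of a section of a rank two vector bundle.
More generally, on a Cohen--Macaulay projective variety of dimension at most five, every local complete intersection of codimension two has a thickening of multiplicity $12$ which is such a zero scheme.
This carries Ferrand's theorem on space curves through the whole range of dimensions in which every biliaison class of bundles contains a smooth subvariety.
\end{abstract}

\maketitle

\section*{Introduction}

A section of a rank two bundle that vanishes in codimension two cuts out a local complete intersection.
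One would like to know which local complete intersections occur in this way.
For schemes the answer is given by the Serre correspondence, and it is restrictive: on $\PP^n$ the scheme must be subcanonical.
For the underlying sets the picture has been as follows.
\begin{enumerate}[leftmargin=*]
\item Every local complete intersection curve in $\PP^3$ has a double structure which is the zero scheme of a section of a rank two bundle. This is a theorem of Ferrand from 1975 \cite{Ferrand}.
\item Doubling requires a line subbundle of the normal bundle, so beyond curves it applies only to special subvarieties \cite{HOV,Manolache}. For instance, doubling an elliptic quintic scroll gives the Horrocks--Mumford bundle \cite{HM,HV}.
\item On $\PP^5$ there are indecomposable rank two bundles in characteristic two, due to Tango \cite{Tango} and to Kumar, Peterson and Rao \cite{KPR}. They come from explicit constructions in which the zero locus is not prescribed.
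\end{enumerate}
Smooth subvarieties of codimension two, on the other hand, are abundant up to $\PP^5$: every biliaison class of bundles contains one \cite{Kleiman}.
Rank two bundles are usually thought to be much rarer.
In his study of biliaison of sheaves, Zhang \cite{Zhang} asks which classes on $\PP^4$ have minimal bundles of rank two, and points to the shortage of examples as the obstacle.

\medskip

We show that in characteristic two the rank two bundles are as abundant as the subvarieties, all the way up to $\PP^5$.
\begin{enumerate}[leftmargin=*, label=(\alph*)]
\item Let $X$ be a Cohen--Macaulay projective variety of dimension at most five, and let $Y\subset X$ be any local complete intersection of codimension two.
For all $m\gg 0$ there is a rank two bundle on $X$ with determinant $\OO(-2m)$ and a section whose zero scheme has cycle $12[Y]$ (Theorem~\ref{Main}).
In higher dimensions the same holds away from a subset of codimension six.
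\item The number $12$ cannot be lowered in this statement (Proposition~\ref{Twelve}).
\item On $\PP^n$ with $3\le n\le 5$, the support of $Y$ can be read off from the biliaison class of the bundle (Theorem~\ref{Recover}).
\end{enumerate}
The principal case is that of a smooth threefold in $\PP^5$.
To our knowledge, no analogue of (1) for threefolds was known in any characteristic.

\medskip

We do not build the thickening one layer at a time, as is done in \cite{BF,Manolache,Vatne}.
We obtain it as the annihilator of a single twisted section $\eta$ of the local cohomology sheaf $\HH^2_Y(\OO_X)$, in the manner of Macaulay's inverse systems.
The advantage is that the thickening is subcanonical as soon as $\eta$ satisfies a local condition.
If $x,y$ are local equations of $Y$, our section has the form
\[
\frac{a^2}{x^6y^2}+\frac{ab+ux+vy}{x^4y^4}+\frac{b^2}{x^2y^6}.
\]
In characteristic two this shape is preserved by every change of the equations $x,y$.
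Moreover, the local condition holds wherever one of the four functions $u,v,a,b$ is nonzero (Theorem~\ref{Local}).
These four functions are subject to no relation, so on a threefold they can be chosen without a common zero.

\medskip

The use of Frobenius to produce thickenings goes back to Cowsik and Nori \cite{CN}, and Mohan Kumar \cite{Kumar} used it to construct bundles on $\PP^4$.
The exponents above were suggested by the torus weights of the Cayley bundle on the five-dimensional quadric, of which Tango's bundle is a pullback up to twist \cite{Faenzi}.
Our proofs use neither of these bundles, but see Example~\ref{Linear}.
The method does not reach $\PP^6$, and it says nothing about characteristic zero.
In particular, it does not decide Hartshorne's splitting conjecture \cite{Hartshorne74}.

\section{Notations and assumptions}

The ground field $k$ is algebraically closed of characteristic two.
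We fix a Cohen--Macaulay projective variety $X$ over $k$ and a very ample line bundle $\OO(1)$.
The letter $Y$ denotes a nonempty closed subscheme of $X$ whose ideal sheaf $\I$ is generated near each point of $Y$ by a regular sequence of length two.
We do not assume that $Y$ is reduced or irreducible.
Its normal bundle is $\N=(\I/\I^2)^*$, and $\N^{(2)}$ is the pullback of $\N$ by the absolute Frobenius of $Y$.
Likewise, $\gamma^{(2)}$ denotes the matrix obtained by squaring the entries of a matrix $\gamma$.
Matrices act on pairs, which are regarded as column vectors.

\medskip

We write $\HH=\HH^2_Y(\OO_X)$ for the local cohomology sheaf.
It is quasi-coherent and supported on $Y$.
We describe its sections by generalized fractions; see for example \cite{Kunz}.
Let $A$ be a noetherian $k$-algebra, and let $f,g\in A$ have zero set $V\subset \Spec A$.
For $c\in A$, the symbol $\gf{c}{f,\,g}$ denotes the image in $H^2_V(A)$ of the \v{C}ech cocycle $c/fg$ on the complement of $V$.
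It is linear in $c$ and has the following standard properties.
\begin{enumerate}[leftmargin=*, label=(F\arabic*)]
\item It is compatible with homomorphisms of $k$-algebras.
\item If $(f',g')=\gamma(f,g)$ for a matrix $\gamma$ over $A$, and $f',g'$ also have zero set $V$, then
\[
\gf{c}{f,\,g}=\gf{c\det\gamma}{f',\,g'}.
\]
\item If $f,g$ is a regular sequence, then the submodule of $H^2_V(A)$ killed by $f$ and $g$ is canonically $\Ext^2_A(A/(f,g),A)$.
It is free of rank one over $A/(f,g)$, with generator $\gf{1}{f,\,g}$.
\end{enumerate}

When a pair $x,y$ is understood, we abbreviate
\[
\br{i,j}=\gf{1}{x^i,\,y^j}\qquad (i,j\ge 1).
\]
Multiplication by $x$ lowers $i$ by one, multiplication by $y$ lowers $j$ by one, and the symbol is zero once an index reaches $0$.

\section{Principal classes}

In this section we restate the Serre correspondence in terms of sections of $\HH$.

\begin{definition}
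Let $\LL$ be a line bundle on $X$.
A local section $\eta$ of $\HH\otimes \LL$ is \emph{principal} at a closed point $z\in Y$ if, in a local trivialization of $\LL$, its germ at $z$ is $\gf{1}{F,\,G}$ for some $F,G\in \OO_{X,z}$ with $\sqrt{(F,G)}=\sqrt{\I_z}$.
\end{definition}

The trivialization does not matter, since a unit can be absorbed into $F$.
The ideal $(F,G)$ has grade two, so $F,G$ is a regular sequence.
By (F3), this ideal is the annihilator of the germ of $\eta$.

\begin{proposition}\label{Serre}
Let $U\subseteq X$ be open, and suppose that $H^2(U,\LL)=0$.
Let $\eta\in H^0(U,\HH\otimes\LL)$ be principal at every closed point of $Y\cap U$.
Then the subscheme $Z\subset U$ defined by $\Ann\eta$ is the zero scheme of a section of a rank two bundle on $U$ with determinant $\LL^{-1}$.
\end{proposition}
\begin{proof}
This is Serre's argument; compare \cite[\S 1]{Hartshorne78}.
By (F3), the subsheaf of $\HH\otimes \LL$ killed by $\I_Z$ is $\sExt^2(\OO_Z,\LL)\cong\sExt^1(\I_Z,\LL)$, and $\eta$ generates it.
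Since $\sHom(\I_Z,\LL)=\LL$, there is an exact sequence
\[
\Ext^1(\I_Z,\LL)\to H^0(U,\sExt^1(\I_Z,\LL))\to H^2(U,\LL)=0.
\]
Hence $\eta$ comes from an extension $0\to \LL\to \F\to \I_Z\to 0$.
At a closed point of $Z$ its class is a unit multiple of the class of the Koszul resolution of $(F,G)$.
So $\F$ is locally free of rank two, and the resulting section of $\F\otimes \LL^{-1}$ has zero scheme $Z$.
We have $\det \F\cong \LL$ away from $Z$, hence everywhere.
\end{proof}

\begin{example}
Let $x,y$ be local equations of $Y$.
The class $(ux+vy)\br{2,2}$ is principal wherever $u$ or $v$ is a unit, and its annihilator is $(ux+vy,x^2,y^2)$.
This is Ferrand's double structure.
The functions $u,v$ generally have common zeros in codimension two on $Y$, which confines the construction to curves.
\end{example}

To treat threefolds we need a class of the same kind with four free coefficients.

\section{A class of length twelve}

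\begin{definition}
For elements $x,y,u,v,a,b$ of a noetherian $k$-algebra $A$, we define classes in $H^2_{(x,y)}(A)$ by
\begin{align*}
q(a,b)&=a^2\br{6,2}+ab\br{4,4}+b^2\br{2,6},\\
\theta(u,v,a,b)&=q(a,b)+(ux+vy)\br{4,4}.
\end{align*}
\end{definition}

We first determine how these classes depend on the pair $x,y$.

\begin{lemma}\label{Change}
Let $\gamma\in \op{GL}_2(A)$ have determinant $\delta$.
Put $(x',y')=\gamma(x,y)$ and $(a',b')=\gamma^{(2)}(a,b)$, and let a prime mark the classes formed with $x',y'$.
Then
\[
\br{4,4}=\delta^4\br{4,4}',\qquad q(a,b)=\delta^2\,q'(a',b').
\]
\end{lemma}
\begin{proof}
The pair $(x'^4,y'^4)$ is obtained from $(x^4,y^4)$ by the matrix of fourth powers of the entries of $\gamma$.
This matrix has determinant $\delta^4$, so (F2) gives the first formula.

For the second we work over $A[s]/(s^3)$, where
\[
x^6=(x^2+sa)(x^4+sax^2+s^2a^2),\qquad y^6=(y^2+sb)(y^4+sby^2+s^2b^2).
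\]
By (F2),
\[
\gf{1}{x^2+sa,\ y^2+sb}=\gf{(x^4+sax^2+s^2a^2)(y^4+sby^2+s^2b^2)}{x^6,\ y^6}.
\]
The coefficient of $s^2$ on the right is $q(a,b)$.
Now $(x'^2+sa',\,y'^2+sb')=\gamma^{(2)}(x^2+sa,\,y^2+sb)$, and $\det\gamma^{(2)}=\delta^2$.
Apply (F2) once more and compare the coefficients of $s^2$.
\end{proof}

The next computation is the heart of the article.

\begin{lemma}\label{Length}
Let $A=k[x,y]$ and let $(u,v,a,b)\in k^4$ be nonzero.
The annihilator of $\theta(u,v,a,b)$ has colength $12$ and is generated by two elements.
\end{lemma}
\begin{proof}
By Lemma~\ref{Change}, a change of coordinates in $\op{SL}_2(k)$ preserves the shape of $\theta$.

Suppose that $a=b=0$.
We may take $ux+vy$ as the first coordinate.
Then $\theta=\br{3,4}$, and its annihilator is $(x^3,y^4)$.

Suppose that $(a,b)\ne 0$.
As $k$ is perfect, we may arrange that $(a,b)=(1,0)$.
With new values of $u$ and $v$, we then have
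\[
\theta=\br{6,2}+u\br{3,4}+v\br{4,3}.
\]
It follows that
\begin{align*}
y^2\theta&=u\br{3,2}+v\br{4,1}, & x^3\theta&=\br{3,2}+v\br{1,3},\\
x^2y\,\theta&=\br{4,1}+u\br{1,3}+v\br{2,2}, & x^4\theta&=\br{2,2}.
\end{align*}
Put $F=y^2+ux^3+vx^2y+v^2x^4$.
In the expansion of $F\theta$, each of the terms $u\br{3,2}$, $v\br{4,1}$, $uv\br{1,3}$ and $v^2\br{2,2}$ occurs exactly twice.
Thus $F\theta=0$.
Clearly $x^6\theta=0$ as well.

The algebra $k[x,y]/(F,x^6)$ is a local complete intersection with basis $x^iy^j$ for $i\le 5$ and $j\le 1$.
Its socle is spanned by $x^5y$.
Since $x^5y\,\theta=\br{1,1}\ne 0$, this algebra acts faithfully on $\theta$.
Therefore $\Ann\theta=(F,x^6)$, which has colength $12$.
\end{proof}

We now allow the coefficients to be arbitrary functions on $X$.

\begin{maintheorem}[Local theorem]\label{Local}
Let $z\in Y$ be a closed point, and let $x,y$ generate $\I_z$.
Let $u,v,a,b\in \OO_{X,z}$, and assume that at least one of them is a unit.
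Then $\eta=\theta(u,v,a,b)$ is principal at $z$.
Its annihilator $J$ satisfies $\I_z^7\subseteq J\subseteq \I_z$.
At each generic point $\xi$ of $Y$ specializing to $z$, we have
\[
\op{length}(\OO_{X,\xi}/J_\xi)=12\cdot\op{length}(\OO_{Y,\xi}).
\]
\end{maintheorem}
\begin{proof}
We treat the universal case and then pull back.

\textbf{Step 1:}
Let $\Lambda=k[u,v,a,b]$ and $R=\Lambda[x,y]$ be polynomial rings, and consider $\theta\in H^2_{(x,y)}(R)$.
Let $H$ be the submodule killed by $x^6$ and $y^6$.
It is a free $\Lambda$-module with basis $\br{i,j}$ for $1\le i,j\le 6$, and it contains $\theta$.
By Lemma~\ref{Length}, the map of free $\Lambda$-modules
\[
R/(x^6,y^6)\to H,\qquad r\mapsto r\theta,
\]
has rank $12$ at every closed point of $\Spec\Lambda$ other than the origin.
Since $\Lambda$ is reduced, the cokernel $H/R\theta$ is locally free away from the origin.
Consequently $R\theta\cong R/K$, where $K=\Ann\theta$, is locally free of rank $12$ there, and its formation commutes with passage to fibers.

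\textbf{Step 2:}
Let $c\ne 0$ be a closed point of $\Spec \Lambda$, and let $\m\subset R$ be the maximal ideal generated by $x$, $y$ and the ideal of $c$.
On a module killed by powers of $x$ and $y$, localization at $\m$ agrees with localization at $c$.
As $R/K$ is flat over $\Lambda$ at $c$, the fiber $K\otimes k(c)$ is the annihilator computed in Lemma~\ref{Length}.
By Nakayama's lemma, $K_\m$ is generated by two elements $F,G$.
The radical of $K_\m$ is $(x,y)$, because $x,y$ are nilpotent in $(R/K)_\m$ and this algebra is free of positive rank over $\Lambda_c$.

By (F3), the module $H'=R_\m\gf{1}{F,\,G}$ is isomorphic to $(R/K)_\m$ and consists of all classes killed by $K_\m$.
Since $x^6,y^6\in K$, we get
\[
R_\m\theta\subseteq H'\subseteq H_\m.
\]
The first two modules have rank $12$ over $\Lambda_c$.
Thus $H'/R_\m\theta$ is a torsion submodule of the free $\Lambda_c$-module $H_\m/R_\m\theta$, and it vanishes.
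So $\theta$ generates $H'$.
After multiplying $F$ by a unit, we have $\theta=\gf{1}{F,\,G}$ over $R_\m$.

\textbf{Step 3:}
Send the six variables to the given elements of $\OO_{X,z}$.
This defines a local homomorphism $R_\m\to \OO_{X,z}$, where $c\ne 0$ is the value of $(u,v,a,b)$ at $z$.
We keep the names $F,G$ for the images.
By (F1) we have $\eta=\gf{1}{F,\,G}$, and $(F,G)$ has the same radical as $\I_z$.
So $\eta$ is principal at $z$, and $J=(F,G)\subseteq \I_z$.
Every monomial of degree $7$ in $x,y$ kills $\br{6,2}$, $\br{4,4}$ and $\br{2,6}$, whence $\I_z^7\subseteq J$.

\textbf{Step 4:}
For a finitely generated $R_\m$-module $M$ killed by a power of $(x,y)$, set
\[
\chi(M)=\sum_i(-1)^i\op{length}\op{Tor}_i^{R_\m}(M,\OO_{X,\xi}).
\]
The lengths are finite because $x,y$ generate an ideal primary to the maximal ideal of $\OO_{X,\xi}$.
The sum is finite because $R_\m$ is regular.
The function $\chi$ is additive in short exact sequences.
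Filter $M$ by powers of $(x,y)$, and take finite free resolutions of the graded pieces over the regular ring $\Lambda_c=R_\m/(x,y)$.
This gives
\[
\chi(M)=(\op{rank}_{\Lambda_c}M)\cdot\chi(\Lambda_c).
\]
Both $x,y$ and $F,G$ are regular sequences in $R_\m$ and in $\OO_{X,\xi}$.
Their Koszul complexes show that $\chi(\Lambda_c)$ is the length of $\OO_{Y,\xi}$, and that $\chi((R/K)_\m)$ is the length of $\OO_{X,\xi}/J_\xi$.
The last assertion follows.
\end{proof}

\section{Zero loci of rank two bundles}

In this section we glue the classes $\theta$ along $Y$.

\begin{maintheorem}[Existence theorem]\label{Main}
Suppose that $\dim X\le 5$.
For every $m\gg 0$ there is a rank two bundle $\E$ on $X$ with $\det\E\cong\OO(-2m)$, and a section of $\E$ whose zero scheme $Z$ satisfies
\[
\I^7\subseteq \I_Z\subseteq \I,\qquad [Z]=12[Y].
\]
If $X$ has arbitrary dimension, the same is true on $X\setminus B$, for some closed subset $B\subset Y$ of codimension at least six in $X$.
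\end{maintheorem}
\begin{proof}
Cover $Y$ by finitely many affine open sets $U_i\subset X$ on which $\I$ is generated by a regular sequence $x_i,y_i$ and $\OO(1)$ is trivial.
A subscript $i$ marks the classes formed with $x_i,y_i$.

\textbf{Step 1: the choice of $m$.}
By Lemma~\ref{Change}, the subsheaves $\I\cdot\br{4,4}_i$ of $\HH|_{U_i}$ agree on overlaps.
They define a coherent subsheaf $\G\subset \HH$.
By (F3) we have $\G|_{U_i}\cong \I/(x_i^4,y_i^4)$.
Hence $\G/\I\G$ is a rank two bundle on $Y$, with local basis $x_i\br{4,4}_i$ and $y_i\br{4,4}_i$.

Take $m$ so large that
\begin{enumerate}[label=(\roman*)]
\item the sheaves $\N^{(2)}\otimes\det\N\otimes\OO(m)$ and $\G(2m)$ are globally generated;
\item $H^1(X,\G(2m))=0$ and $H^2(X,\OO(2m))=0$.
\end{enumerate}
Choose a generator $e_i$ of $\OO(m)$ on $U_i$.

\textbf{Step 2: the coefficients $a$ and $b$.}
Let $\sigma$ be a general section of the rank two bundle $\N^{(2)}\otimes\det\N\otimes\OO(m)$ on $Y$.
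By (i), its zero set $C$ has dimension at most $\dim Y-2$.
The elements $x_i,y_i,e_i$ trivialize this bundle on $Y\cap U_i$.
Let $a_i,b_i\in \OO_X(U_i)$ be lifts of the coordinates of $\sigma$.
We claim that the local sections
\[
q_i(a_i,b_i)\otimes e_i^2\in H^0(U_i,\HH(2m))
\]
agree on overlaps modulo $\G(2m)$.

First we check that $q(a,b)$ modulo $\G$ depends only on $a$ and $b$ modulo $\I$.
For $f=\lambda x+\mu y$ we have $f^2=\lambda^2x^2+\mu^2y^2$, and so
\[
q(a+f,b)-q(a,b)=f^2\br{6,2}+fb\br{4,4}=(\lambda^2y^2+fb)\br{4,4}.
\]
This lies in $\G$.
The same holds for $b$ by symmetry.

Next, near a point of $Y\cap U_i\cap U_j$, write $(x_j,y_j)=\gamma(x_i,y_i)$ and $e_i=\epsilon e_j$, where $\gamma$ is invertible with determinant $\delta$.
In passing from $U_i$ to $U_j$, the coordinates of a section of $\N$ are multiplied by $\gamma$.
Therefore
\[
(a_j,b_j)\equiv \delta\epsilon\,\gamma^{(2)}(a_i,b_i)\pmod{\I}.
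\]
On the other hand, $q$ is homogeneous of degree two in $(a,b)$, so Lemma~\ref{Change} gives
\[
q_i(a_i,b_i)\otimes e_i^2=q_j\big(\delta\epsilon\,\gamma^{(2)}(a_i,b_i)\big)\otimes e_j^2.
\]
The claim follows.

We have obtained a global section of $(\HH/\G)(2m)$.
By (ii) it lifts to a section $\eta_0\in H^0(X,\HH(2m))$.

\textbf{Step 3: the coefficients $u$ and $v$.}
Let $W=H^0(X,\G(2m))$.
For $g\in W$, the section $\eta=\eta_0+g$ differs on $U_i$ from $q_i(a_i,b_i)\otimes e_i^2$ by a section of $\G(2m)$.
Thus
\[
\eta|_{U_i}=\theta_i(u_i,v_i,a_i,b_i)\otimes e_i^2
\]
for some $u_i,v_i\in \OO_X(U_i)$.
Their restrictions to $Y$ are the coordinates of that difference in $(\G/\I\G)(2m)$, and they depend affine-linearly on $g$.
By (i), the map
\[
W\to k^2,\qquad g\mapsto (u_i(z),v_i(z)),
\]
is surjective for every closed point $z\in Y\cap U_i$.
Hence the set of pairs $(z,g)\in (C\cap U_i)\times W$ with $u_i(z)=v_i(z)=0$ has dimension at most $\dim C+\dim W-2$.
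For general $g$, each of the finitely many sets
\[
B_i=\{z\in Y\cap U_i\mid u_i(z)=v_i(z)=a_i(z)=b_i(z)=0\}
\]
therefore has dimension at most $\dim Y-4=\dim X-6$.
Fix such a $g$, and let $B$ be the closure of $\bigcup_i B_i$.
If $\dim X\le 5$, then $B$ is empty.

\textbf{Step 4: the bundle.}
Put $U=X\setminus B$.
By Theorem~\ref{Local}, the section $\eta$ is principal at every closed point of $Y\cap U$.
Since $X$ is Cohen--Macaulay and $B$ has codimension at least six, we have
\[
H^2(U,\OO(2m))=H^2(X,\OO(2m))=0.
\]
Proposition~\ref{Serre}, applied with $\LL=\OO(2m)$, now gives the bundle and its section.
The zero scheme is defined by $\Ann\eta$, so the two assertions on $Z$ are part of Theorem~\ref{Local}.
\end{proof}

Conversely, a zero scheme of codimension two is always a local complete intersection.
We obtain a description of the possible zero sets.

\begin{corollary}
Suppose that $\dim X\le 5$.
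A closed subset of pure codimension two is the zero set of a section of a rank two bundle if and only if it is the support of a subscheme locally defined by two equations.
In particular, every smooth threefold in $\PP^5_k$ is such a zero set.
\end{corollary}

The multiplicity in Theorem~\ref{Main} is forced, even when $Y$ is a linear space.

\begin{proposition}\label{Twelve}
Let $n\ge 4$ and let $\mu$ be an integer.
Suppose that for every $m\gg 0$ there is a rank two bundle $\E$ on $\PP^n_k$ with $c_1=-2m$ and $c_2=\mu$.
Then $12$ divides $\mu$.
\end{proposition}
\begin{proof}
We may restrict to $\PP^4_k$.
The bundle $\E(m)$ has $c_1=0$ and second Chern class $c=\mu-m^2$.
By Riemann--Roch,
\[
\chi(\E(m))=2-3c+\frac{c(c+1)}{12}.
\]
So for $r=3$ and for $r=4$, the integer $c$ is congruent to $0$ or $-1$ modulo $r$.
Taking $m\equiv 0$ and $m\equiv 1\pmod{12}$, we see that this applies to both $\mu$ and $\mu-1$.
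Hence $r$ divides $\mu$.
\end{proof}

\section{Applications}

We now take $X=\PP^n_k$ with $3\le n\le 5$.
If $Y$ has degree $d$, the bundle of Theorem~\ref{Main} has $c_1=-2m$ and $c_2=12d$, and it lies in an exact sequence
\[
0\to \OO\to \E\to \I_Z(-2m)\to 0.
\]
For $m>0$ it is unstable, and the given section is its only section up to scalars.
It is also indecomposable, since otherwise $Z$ would be a complete intersection of two hypersurfaces whose degrees add up to $-2m$.

\begin{example}
Let $Y=\PP^1\times\PP^2$ be the Segre threefold in $\PP^5_k$.
It is not subcanonical.
Its normal bundle restricts to the tangent bundle on each plane $\{p\}\times \PP^2$, so it has no line subbundle and Ferrand's doubling is impossible.
Nevertheless, for all $m\gg 0$ it is the zero set of a section of a rank two bundle with $c_1=-2m$ and $c_2=36$.
\end{example}

\begin{example}\label{Linear}
Let $x,y,u,v,a,b$ be the homogeneous coordinates of $\PP^5_k$, and let $Y$ be the linear space $x=y=0$.
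Then $\theta(u,v,a,b)$ is itself a section of $\HH(-6)$, and it is principal everywhere by Theorem~\ref{Local}.
Proposition~\ref{Serre} gives a rank two bundle with $c_1=6$ and $c_2=12$.
Its twist by $\OO(-3)$ has $c_1=0$ and $c_2=3$, which are the Chern classes of Tango's bundle \cite{Tango}.
\end{example}

We turn to biliaison.
In the terminology of \cite{Zhang}, this is the equivalence relation on sheaves generated by passing from $\F$ to $\F'$ whenever there is an exact sequence
\[
0\to \mathscr{A}\to \F\oplus\mathscr{B}\to \F'\to 0
\]
with $\mathscr{A}$ and $\mathscr{B}$ direct sums of line bundles.
The graded module $H^1_*(\F)=\bigoplus_l H^1(\F(l))$ is an invariant of the class.
The minimal bundles of a class have the least rank among its bundles \cite[\S 4]{Zhang}.

\begin{maintheorem}[Reconstruction theorem]\label{Recover}
Let $e$ be an integer such that $\I(e)$ is globally generated, and let $\E$ be a bundle constructed in the proof of Theorem~\ref{Main}.
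If $m\gg 0$, then the support of $Y$ is the common zero set of the forms of degree $7e$ that annihilate $H^1_*(\E)$.
The minimal bundles in the biliaison class of $\E$ have rank two.
\end{maintheorem}
\begin{proof}
Up to a shift, $H^1_*(\E)$ is the module $M=H^1_*(\I_Z)$.
This module is a quotient of $H^0_*(\OO_Z)$, and the two agree in negative degrees.
Since $\I^7\subseteq \I_Z$, the seventh power of any form in $H^0(\I(e))$ annihilates $M$.
So the common zero set is contained in $Y$.

For the other inclusion, recall from (F3) that the subsheaf of $\HH(2m)$ killed by $\I_Z$ is $\OO_X\cdot \eta\cong\OO_Z$.
It contains the subsheaf killed by $\I$, which is $(\det\N)(2m)$.
Take $m$ so large that $(\det\N)(2m-7e-1)$ is globally generated.
Let $f$ be a form of degree $7e$ which does not vanish identically on $Y$.
Then $f$ does not kill the subspace
\[
H^0\big((\det \N)(2m-7e-1)\big)\subseteq H^0(\OO_Z(-7e-1))=M_{-7e-1},
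\]
where the products are taken in $H^0(\OO_Z(-1))=M_{-1}$.
Thus $f$ does not annihilate $M$.
This proves the first assertion.

In particular $M\ne 0$, so the class of $\E$ contains neither the zero sheaf nor a line bundle.
The least rank of a bundle in it is therefore two.
\end{proof}

Hence two subschemes with different supports give bundles in different biliaison classes, once $m$ is large for both.

\medskip

The subscheme $Y$ may itself be taken in any class.
Indeed, let $\F$ be a bundle of rank $r\ge 2$ on $\PP^n_k$ with $3\le n\le 5$.
By a theorem of Kleiman \cite{Kleiman}, for $l\gg 0$ the cokernel of $r-1$ general sections of $\F(l)$ is the twisted ideal sheaf of a smooth subvariety of codimension two.
Applying this twice gives the following.

\begin{corollary}
Every biliaison class of bundles on $\PP^n_k$, $3\le n\le 5$, contains the twisted ideal sheaf of a smooth subvariety $Y$ which is the zero set of a section of an indecomposable rank two bundle.
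Moreover, every smooth $Y$ of codimension two has a thickening $Z$ of multiplicity $12$ such that $\I_Z$ is biliaison equivalent, up to twist, to the ideal sheaf of a smooth subcanonical subvariety which is not a complete intersection.
\end{corollary}
\begin{proof}
After adding line bundles, we may represent the class by a bundle of rank at least two.
Kleiman's theorem provides $Y$, and Theorem~\ref{Main} provides $\E$ and $Z$.

For the second assertion, let $Y'$ be the zero scheme of a general section of $\E(l)$ with $l\gg 0$.
It is smooth and subcanonical.
Twists of $\I_Z$ and $\I_{Y'}$ both lie in the class of $\E$.
Finally $H^1_*(\I_{Y'})\ne 0$ by Theorem~\ref{Recover}, so $Y'$ is not a complete intersection.
\end{proof}

These results do not give the characterization of classes with minimal rank two requested in \cite{Zhang}.
They do show that in characteristic two any such characterization must account for every smooth subvariety of codimension two, on $\PP^5_k$ as well as on $\PP^4_k$.

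\begin{question}
Is every smooth threefold in $\PP^5$ the zero set of a section of a rank two bundle when the characteristic is not two?
\end{question}

Both Lemma~\ref{Change} and Lemma~\ref{Length} use the characteristic in an essential way, so a different class would be needed.

\begin{thebibliography}{99}

\bibitem{Ferrand}
D. Ferrand, \emph{Courbes gauches et fibr\'es de rang 2}, C. R. Acad. Sci. Paris \textbf{281} (1975), A345--A347.

\bibitem{HOV}
K. Hulek, C. Okonek and A. Van de Ven, \emph{Multiplicity-2 structures on Castelnuovo surfaces}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) \textbf{13} (1986), 427--448.

\bibitem{Manolache}
N. Manolache, \emph{Cohen--Macaulay nilpotent schemes}, arXiv:math/0312514.

\bibitem{HM}
G. Horrocks and D. Mumford, \emph{A rank 2 vector bundle on $\PP^4$ with 15,000 symmetries}, Topology \textbf{12} (1973), 63--81.

\bibitem{HV}
K. Hulek and A. Van de Ven, \emph{The Horrocks--Mumford bundle and the Ferrand construction}, Manuscripta Math. \textbf{50} (1985), 313--335.

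\bibitem{Tango}
H. Tango, \emph{On morphisms from projective space $\PP^n$ to the Grassmann variety $\op{Gr}(n,d)$}, J. Math. Kyoto Univ. \textbf{16} (1976), 201--207.

\bibitem{KPR}
N. Mohan Kumar, C. Peterson and A. P. Rao, \emph{Construction of low rank vector bundles on $\PP^4$ and $\PP^5$}, J. Algebraic Geom. \textbf{11} (2002), 203--217.

\bibitem{Kleiman}
S. L. Kleiman, \emph{Geometry on Grassmannians and applications to splitting bundles and smoothing cycles}, Publ. Math. IH\'ES \textbf{36} (1969), 281--297.

\bibitem{Zhang}
M. Zhang, \emph{Biliaison of sheaves}, arXiv preprint, 2020.

\bibitem{BF}
C. B\u{a}nic\u{a} and O. Forster, \emph{Multiplicity structures on space curves}, Contemp. Math. \textbf{58} (1986), 47--64.

\bibitem{Vatne}
J. E. Vatne, \emph{Multiple structures}, arXiv:math/0210042.

\bibitem{CN}
R. C. Cowsik and M. V. Nori, \emph{Affine curves in characteristic $p$ are set theoretic complete intersections}, Invent. Math. \textbf{45} (1978), 111--114.

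\bibitem{Kumar}
N. Mohan Kumar, \emph{Construction of rank two vector bundles on $\PP^4$ in positive characteristic}, Invent. Math. \textbf{130} (1997), 277--286.

\bibitem{Faenzi}
D. Faenzi, \emph{A geometric construction of Tango bundle on $\PP^5$}, arXiv:math/0111207.

\bibitem{Hartshorne74}
R. Hartshorne, \emph{Varieties of small codimension in projective space}, Bull. Amer. Math. Soc. \textbf{80} (1974), 1017--1032.

\bibitem{Kunz}
E. Kunz, \emph{Residues and duality for projective algebraic varieties}, University Lecture Series \textbf{47}, Amer. Math. Soc., 2008.

\bibitem{Hartshorne78}
R. Hartshorne, \emph{Stable vector bundles of rank 2 on $\PP^3$}, Math. Ann. \textbf{238} (1978), 229--280.

\end{thebibliography}

\end{document}
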